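\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zf}{\textsf{\textup{ZF}}}
\newcommand{\zfc}{\textsf{\textup{ZFC}}}
\newcommand{\dc}{\textsf{\textup{DC}}}
\newcommand{\ad}{\textsf{\textup{AD}}}
\newcommand{\s}{\subseteq}
\newcommand{\res}{\mathbin\upharpoonright}
\newcommand{\cat}{{}^\smallfrown}
\newcommand{\Pc}{\mathcal P_{\omega_1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lh}{lh}
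\DeclareMathOperator{\ran}{ran}

\title{Dependent Choice with only one uncountable regular cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting with a proper class of Woodin limits of Woodin cardinals, we construct a model of $\zf+\dc$ in which $\omega_1$ is the only uncountable regular cardinal. This answers a question of Woodin. The model sits inside a Prikry-type extension of a Chang model, and our analysis of it has parallels with the capturing and constellation method from the theory of higher Solovay models.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The regularity of successor cardinals is among the first consequences of the Axiom of Choice. Without choice it can fail everywhere: Gitik \cite{Gitik} used strongly compact cardinals to build a model of $\zf$ in which every aleph has cofinality $\omega$. Even countable choice is false in such a model, since it makes the cofinality of every successor aleph uncountable.

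Under the axiom of Dependent Choice ($\dc$) there are deeper restrictions. Shelah \cite{Shelah} developed a part of pcf theory in $\zf+\dc$ and proved, for instance, that $\kappa^+$ is regular whenever $\kappa$ is singular of uncountable cofinality and $|H(\kappa)|=\kappa$. This leaves open whether $\dc$ produces any regular cardinal beyond $\omega_1$, and the following question of Woodin (see \cite{AHJ}) asks for the analogue of Gitik's theorem:

\begin{quote}
Is $\zf+\dc$ consistent with the statement that $\omega_1$ is the only uncountable regular cardinal?
\end{quote}

To our knowledge, the best previous result is due to Apter, Henle and Jackson \cite{AHJ}. From polarized partition relations under determinacy they obtained a model of $\zf+\dc$ in which $\omega_1$ is the only uncountable regular cardinal $\leq\omega_{\omega_1+1}$. More recently, Goldberg and Sargsyan \cite[\S3.4]{GS} have studied measures on the regular cardinals of Nairian models in connection with Gitik's theorem. In this paper we give a full answer to Woodin's question.

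\begin{theorem}[Main theorem]\label{thm:main}
Assume that there is a proper class of Woodin cardinals which are limits of Woodin cardinals. Let $\theta$ be an inaccessible limit of measurable cardinals. Then a set-generic extension of $V$ has an inner model $N$ such that the following hold in $V_\theta^N$:
\begin{enumerate}
\item $\zf+\dc$;
\item every limit ordinal has cofinality $\omega$ or $\omega_1$;
\item $\omega_1$ is the only uncountable regular cardinal, and $\cf(\omega_{\alpha+1})=\omega_1$ for all $\alpha$.
\end{enumerate}
\end{theorem}

The proof has parallels with the work of Poveda and Thei \cite{PT} on higher Solovay models, which continues that of Dimonte, Poveda and Thei \cite{DPT}. They control the definable sets of a large Prikry-type extension by two principles. \emph{Capturing} places the parameters of a definition in a small part of the generic. \emph{Constellation} allows one to exchange the rest of the generic without changing the model in which the definition is evaluated. Following Kafkoulis \cite{Kaf}, they combine these with the Prikry property and the Mathias criterion to obtain a partition relation for definable colorings of $\omega$-sequences.

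We borrow the names of these two principles, and work over a Chang model $M$ with a different forcing. First we prove a partition theorem for countable chains of countable sets, whose top sections are Prikry generic over a small structure. Then we force an $\omega_1$-sequence $\bg$ of countable sets covering $\theta$. The model $N$ retains only the sequences $\langle\sup(\bg(\delta)\cap\lambda)\mid\delta<\omega_1\rangle$, for countably many $\lambda$ at a time, and a constellation lemma shows that these decide the sets of $N$.

Two difficulties have no counterpart in \cite{PT}. The first is that each of the $\theta$ many retained sequences might contribute its own subset of $\omega_1$, and this would destroy the Power Set axiom. We rule this out by applying an elementary embedding $j\colon M\to M$ twice (Theorem~\ref{thm:reduction}). The second is that a regular cardinal of $M$ may have cofinality $\omega_1$ in $V$, so we cannot assume that its measure is more than countably complete. To preserve $\dc$ we therefore work with chains whose length depends on their own entries.

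Several older ideas are used as well. Changing cofinalities with countable stems is due to Henle \cite{Henle}, and our notion of an $\alpha$-point imitates the order of a point in Radin forcing \cite{Radin}. The action of ultrapower embeddings on the Chang model goes back to Kunen \cite{Kunen}. Playing the range of an embedding against the club filter is the idea of Woodin's proof of the Kunen inconsistency (see \cite[\S23]{Kan}). The two substantial results that we quote without proof are Facts~\ref{fact:woodin} and~\ref{fact:proj}.

Section~\ref{sec:prelim} reviews the Chang model and $\infty$-Borel codes. Section~\ref{sec:chains} contains the combinatorics of chains. In Section~\ref{sec:model} we define $N$ and prove Theorem~\ref{thm:main}, and Section~\ref{sec:open} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $V$ satisfies $\zfc$. Unless stated otherwise, $\omega_1$, clubs, cofinalities and sets of countable sequences are those of $V$.

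\subsection{Review of the Chang model with club filters}

Let $\mathcal C_\lambda$ be the club filter on $\Pc({}^\omega\lambda)$, and let
$$\mathrm{CM}^+=L\bigl(\textstyle\bigcup_{\lambda}{}^\omega\lambda\bigr)[\langle\mathcal C_\lambda\mid\lambda\in\mathrm{Ord}\rangle].$$
Woodin showed that the club filters witness the supercompactness of $\omega_1$ in this model.

\begin{fact}[Woodin \cite{Woodin}; see also {\cite[\S1]{IT}}]\label{fact:woodin}
Assume that there is a proper class of Woodin limits of Woodin cardinals. Then, for every $\lambda$, each subset of $\Pc({}^\omega\lambda)$ in $\mathrm{CM}^+$ contains a club or is disjoint from one.
\end{fact}

Fix inaccessible cardinals $\theta<\Lambda$, with $\theta$ a limit of measurable cardinals. Set
$$\Omega={}^\omega\Lambda,\qquad M=L(\Omega)[\mathcal C_\Lambda],\qquad \mu=\mathcal C_\Lambda\cap M.$$
Since $M\s\mathrm{CM}^+$, Fact~\ref{fact:woodin} gives the following statement, which is our only use of Woodin cardinals:
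\begin{equation}\tag{W}
\text{$\mu$ is an ultrafilter on $\mathcal P(\Pc(\Omega))\cap M$.}
\end{equation}
We assume (W) from now on. Countable sequences from $\Omega$ are coded by members of $\Omega$, and every set in $M$ is ordinal definable in $M$ from $\mu$ and a member of $\Omega$. Hence $M\models\dc$, by the same argument as for $L(\mathbb R)$. Moreover, $\omega_1$ is measurable in $M$. So, in $M$, every well-orderable family of subsets of a countable set is countable.

\begin{lemma}\label{lem:closure}
Let $X\in M\cap V_\Lambda$ be non-empty. Then ${}^\omega X\s M$, and every subset of $\Pc(X)$ in $M$ contains a club or is disjoint from one. The resulting ultrafilter belongs to $M$ and is uniformly definable there from $\mu$ and $X$.
\end{lemma}
\begin{proof}
For each $x\in\Omega$, the members of $X$ that are ordinal definable in $M$ from $\mu$ and $x$ are canonically well-ordered in type less than $\Lambda$. So $M$ contains a surjection from $\Lambda\times\Omega$ onto $X$, and hence a surjection $k\colon\Omega\to X$. This gives ${}^\omega X\s M$. For any such $k$, a set $A\s\Pc(X)$ contains a club if and only if $\{a\mid k``a\in A\}$ does.
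\end{proof}

\begin{lemma}\label{lem:j}
Let $j\colon V\to V'$ be the ultrapower by a normal measure on some $\kappa<\theta$. Then $j\res M\colon M\to M$ is elementary, $j(\theta)=\theta$ and $j(\mu)=\mu$.
\end{lemma}
\begin{proof}
The inaccessibles $\theta$ and $\Lambda$ are fixed by $j$. As $V'$ is closed under $\omega$-sequences, $j(\Omega)=\Omega$ and $j(\mathcal C_\Lambda)\s\mathcal C_\Lambda$. By elementarity, $j(\mathcal C_\Lambda)$ measures every subset of $\Pc(\Omega)$ in $j(M)=L(\Omega)[j(\mathcal C_\Lambda)]$. Thus the two filters agree on $j(M)$. By induction on the levels, the two constructible hierarchies coincide.
\end{proof}

\subsection{Review of $\infty$-Borel codes}

Suppose that a space is equipped with a well-ordered family of \emph{basic} sets. An \emph{$\infty$-Borel code} is a well-ordered list of instructions, called \emph{nodes}, with a last element. Each node describes a basic set, the complement of the set described by an earlier node, or the union of the sets described by some earlier nodes. The coded set is the one described by the last node. In a power of $\Omega$, a basic set prescribes one value of one coordinate. In $\Pc(\theta)$, the basic sets are $\{a\mid\xi\in a\}$ for $\xi<\theta$.

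\begin{fact}[{\cite[\S4]{IT}}, after Woodin]\label{fact:proj}
Assume $\zf+\dc$, and let $\nu$ be a fine countably complete ultrafilter on $\Pc({}^\omega\lambda)$. There is a class function, ordinal definable from $\nu$, which sends each code for a set $B\s({}^\omega\lambda)^{n+1}$ to a code for $\{\vec x\mid\exists y\,(\vec x,y)\in B\}$.
\end{fact}

In \cite{IT} this is phrased for codes of the form ``$L[S,\vec x]\models\varphi(S,\vec x)$'', which translate uniformly to and from ours. It is used there to obtain codes in the pure Chang model. We need to accommodate the predicate $\mu$.

\begin{prop}\label{prop:borel}
In $M$, every subset of $\Omega$ and every subset of $\Pc(\theta)$ has an $\infty$-Borel code.
\end{prop}
\begin{proof}
Work in $M$. Suppose that $S$ is a code for a set $B\s\Omega\times{}^\omega\Omega$ such that the truth of $(x,y)\in B$ depends only on $x$ and $a=\ran(y)$. We write $B(x,a)$ for this relation. For non-empty countable $a\s\Omega$ and $q\in{}^{<\omega}a$, define $q\Vdash_{x,a}\eta$ by recursion on the nodes $\eta$ of $S$. A basic set is forced if the value it prescribes is taken by $x$ or by the relevant entry of $q$. A union is forced if one of its terms is forced. The complement of $\eta$ is forced if no extension of $q$ in ${}^{<\omega}a$ forces $\eta$.

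For each $\eta$, the set of those $q$ which either force $\eta$ or have no extension forcing $\eta$ is dense. These dense sets form a well-orderable family, so there are only countably many. Thus every $q$ extends to an enumeration $y$ of $a$ which meets all of them. By induction, $(x,y)$ lies in the set described by $\eta$ exactly when an initial segment of $y$ forces $\eta$. Therefore
\begin{equation}\label{eq:force}
B(x,a)\iff\text{some $q\in{}^{<\omega}a$ forces the last node of $S$.}
\end{equation}

\begin{claim}\label{claim:aa}
A code for $\{x\mid B(x,a)\text{ for $\mu$-almost all }a\}$ is uniformly definable from $S$ and $\mu$.
\end{claim}
\begin{proof}[Proof of claim]
The functions $f$ from $\Pc(\Omega)$ to the nodes of $S$ are well-ordered modulo $\mu$. By recursion along this order we assign codes to the sets
$$D_f=\{(x,q)\in\Omega\times{}^{<\omega}\Omega\mid q\Vdash_{x,a}f(a)\text{ for almost all }a\}.$$
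Suppose that $f(a)$ is almost always basic. A pair $(x,q)$ forces only countably many basic sets. So $D_f$ is empty unless $f(a)$ almost always describes the same set, in which case it has an evident code. If $f(a)$ is almost always a union, then $D_f$ is the union of the $D_{f'}$ for which $f'(a)$ is almost always a term of $f(a)$; to see this, choose the least forced term. If $f(a)$ is almost always the complement of $f'(a)$, then normality of $\mu$ gives
$$(x,q)\in D_f\iff\neg\exists q'\supseteq q\ (x,q')\in D_{f'},$$
and Fact~\ref{fact:proj} applies. Finally, let $f$ be constantly the last node. By \eqref{eq:force} and normality, the set in the claim is the projection of $D_f$.
\end{proof}

Every member of a level $M_\gamma$ of $M$ has the form $t(x)$, where $x\in\Omega$ and $t$ belongs to a well-ordered set of terms. As in \cite[\S4]{IT}, we assign codes to the sets $\{\vec x\mid M_\gamma\models\varphi(t_0(x_0),\dots,t_n(x_n))\}$ by recursion on $\gamma$ and $\varphi$. Membership and equality reduce to formulas over earlier levels. A quantifier is a union over terms followed by a projection, so it is handled by Fact~\ref{fact:proj}. This treats the formulas over $M_\gamma$ which do not mention $\mu$. Among them are ``$t(x)\s\Pc(\Omega)$'' and ``the set enumerated by $y$ belongs to $t(x)$''. Claim~\ref{claim:aa} now gives a code for ``$t(x)\in\mu$'', and we continue through the remaining formulas. Thus every subset of $\Omega$ has a code.

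Lastly, let $A\s\Pc(\theta)$; we may disregard the empty set. Identify ordinals with constant sequences, and take a code for $\{y\mid\ran(y)\in A\}$. The conditions $q$ now range over the well-ordered set ${}^{<\omega}\theta$. So the recursive definition of forcing is itself a code for each set $\{a\mid q\in{}^{<\omega}a\text{ and }q\Vdash_a\eta\}$. By \eqref{eq:force}, $A$ is a well-ordered union of such sets.
\end{proof}

\section{Combinatorics of chains}\label{sec:chains}

Let $\cS$ be the set of sequences of countable length with entries in $\Pc(\theta)$. By Lemma~\ref{lem:closure}, $\cS\in M$. For a sequence $g$, we write $g\res[\gamma,\delta)$ for its segment between $\gamma$ and $\delta$, and $g^\gamma$ for its tail from $\gamma$ on, both reindexed to start at $0$.

\subsection{Chains and $\alpha$-points}

\begin{definition}
Let $p\in V_\Lambda$. A \emph{$p$-chain} is a sequence $g=\langle H_\delta\cap\theta\mid\delta<\omega_1\rangle$, where each $H_\delta$ is a countable elementary submodel of $V_\Lambda$ containing $p$, $\theta$ and $\langle H_\gamma\mid\gamma<\delta\rangle$. A property holds for \emph{almost every chain} if, for some $p$, it holds for all $p$-chains.
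\end{definition}

There are $p$-chains for every $p$, and ``almost every'' is preserved by countable conjunctions. The model $H_\delta$ contains $g\res\delta$ and all ordinals $\leq\delta$, and $g^\delta$ is a $q$-chain for every $q\in H_\delta$. Taking for $p$ a sequence of witnesses, we obtain the following \emph{tail principle}.
\begin{quote}
Let $I\in V_\Lambda$, and suppose that each of the properties $\Phi_i$, $i\in I$, holds for almost every chain. Then there is $p$ such that, for every $p$-chain $g$ as above, $g^\delta$ satisfies $\Phi_i$ whenever $i\in I\cap H_\delta$.
\end{quote}

\begin{definition}
Let $g$ be a chain. By recursion on $\alpha<\theta$, call $\delta\in(0,\omega_1)$ an \emph{$\alpha$-point} of $g$ if, for every $\beta\in\alpha\cap\bigcup_{\gamma<\delta}g(\gamma)$ and every $\gamma<\delta$, there is a $\beta$-point in $(\gamma,\delta)$. Let $\ell_\alpha(g)$ be the least $\alpha$-point.
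\end{definition}

\begin{lemma}\label{lem:points}
Let $g$ be a chain and $\alpha<\theta$.
\begin{enumerate}
\item The $\alpha$-points are unbounded in $\omega_1$, and they are $\beta$-points for all $\beta\leq\alpha$.
\item The least $\alpha$-point of $g$ above $\delta$ is $\delta+\ell_\alpha(g^\delta)$.
\item If $\alpha\in g(0)$, then $\ell_{\alpha+1}(g)$ is a limit of $\alpha$-points.
\item If $\alpha\s g(0)$, then $\ell_\alpha(g)\geq\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Unboundedness follows by induction on $\alpha$, closing off under countably many requirements in $\omega$ steps. As $g$ is $\s$-increasing, another induction shows that for $\varepsilon>0$, $\delta+\varepsilon$ is an $\alpha$-point of $g$ if and only if $\varepsilon$ is an $\alpha$-point of $g^\delta$. This gives (2). Clause (4) is an induction on $\alpha$, and the rest is immediate from the definition.
\end{proof}

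\subsection{A partition theorem}

For $\alpha<\theta$ define
$$U_\alpha=\{X\in\mathcal P(\cS)\cap M\mid g\res\ell_\alpha(g)\in X\text{ for almost every chain }g\}.$$

\begin{theorem}\label{thm:partition}
Each $U_\alpha$ is a countably complete ultrafilter on $\mathcal P(\cS)\cap M$. The sequence $\langle U_\alpha\mid\alpha<\theta\rangle$ belongs to $M$ and is definable there from $\mu$ and $\theta$.
\end{theorem}
\begin{proof}
Clearly $U_\alpha$ is a countably complete filter. We show by induction that it is an ultrafilter, uniformly definable in $M$ from $\mu$, $\theta$ and $\langle U_\beta\mid\beta<\alpha\rangle$. The whole sequence is then obtained by recursion in $M$. Since $\ell_0(g)=1$, the case $\alpha=0$ is Lemma~\ref{lem:closure}.

Let $\alpha>0$ and $\cT={}^{<\omega}\cS$. A \emph{schedule} is a function $f\colon\cT\to\alpha$ in $M$ with the following property: if $b\in{}^\omega\cS$ and $\beta<\alpha$ belongs to an entry of some $b(m)$, then $\beta\leq f(b\res n)$ for all large $n$. Schedules exist. If $\cf(\alpha)>\omega$, let $f(x)$ be the supremum of the ordinals below $\alpha$ occurring in $x$. Otherwise let $f(x)=\beta_{\lh(x)}$, for a non-decreasing sequence $\langle\beta_n\mid n<\omega\rangle$ cofinal in $\alpha$. Fix a schedule $f$. For $K\in\mathcal P(\cT)\cap M$ set
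$$\partial K=\{x\in\cT\mid\{u\in\cS\mid x\cat\langle u\rangle\in K\}\in U_{f(x)}\}.$$
By the induction hypothesis, $\partial$ belongs to $M$ and commutes with complements and countable unions. Call $K$ \emph{stable} if $\partial K=K$.

Let $Y$ be the disjoint union of $\cT$ and $\mathcal P(\cT)\cap M$, and let $\tau\in\Pc(Y)$. In analogy with the Mathias criterion, call $b\in{}^\omega\cS$ \emph{$\tau$-generic} if $b\res n\in\tau$ for all $n$ and, for each $K\in\tau$,
\begin{equation}\label{eq:generic}
b\res(n+1)\in K\iff b\res n\in\partial K
\end{equation}
for all large $n$. Say that $b$ \emph{ends in} $K$ if $b\res n\in K$ for all large $n$. A stable set $K$ \emph{decides} $A\s{}^\omega\cS$ \emph{over} $\tau$ if a $\tau$-generic $b$ belongs to $A$ exactly when it ends in $K$. All these notions are computed correctly in $M$.

Fix $X\in\mathcal P(\cS)\cap M$, and let $A$ be the set of those $b$ whose concatenation $b(0)\cat b(1)\cat\cdots$ lies in $X$. Each $b$ is canonically represented by a countable subset of $\omega\times\omega_1\times\theta$, whose $n$-th section describes $b(n)$. By Proposition~\ref{prop:borel}, $A$ has a code $S\in M$ in which each basic set depends on a single coordinate of $b$. Call a set \emph{$\tau$-definable} if it is ordinal definable in $M$ from $\tau$, $S$ and $\partial$.

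\begin{claim}\label{claim:trace}
For club many $\tau$, every $\tau$-definable subset of $\cT\cap\tau$ has the form $K\cap\tau$ with $K\in\tau$.
\end{claim}
\begin{proof}[Proof of claim]
Otherwise, by Lemma~\ref{lem:closure}, there is a counterexample for club many $\tau$. Let $k(\tau)$ be the least one, and let $K$ be the set of those $x$ which lie in $k(\tau)$ for club many $\tau$. Both $k$ and $K$ belong to $M$. If $x\notin K$, then $x\notin k(\tau)$ for club many $\tau$. Taking a diagonal intersection, we find club many $\tau$ with $K\in\tau$ and $k(\tau)=K\cap\tau$. This is a contradiction.
\end{proof}

\begin{claim}\label{claim:decide}
For club many $\tau$, some stable $K\in\tau$ decides $A$ over $\tau$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\tau=H\cap Y$ be as in Claim~\ref{claim:trace}, where $H\prec V_\Lambda$ is countable and contains $Y$, $f$ and $\langle U_\beta\mid\beta<\alpha\rangle$. We begin with two observations.

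First, at most one stable member of $\tau$ decides a given set. Indeed, let $K,L\in\tau$ be stable with $K\setminus L\neq\emptyset$. By elementarity there is $x\in\tau\cap(K\setminus L)$. Enumerate the subsets of $\cT$ that belong to $\tau$, and extend $x$ one step at a time inside $H$, satisfying \eqref{eq:generic} at stage $n$ for $K$, $L$ and the first $n$ of these sets. The result is $\tau$-generic and ends in $K\setminus L$.

Second, suppose that $K\in\tau$ and $K\s\partial K$. Then $\overline K=\bigcup_{m<\omega}\partial^mK$ is stable and belongs to $\tau$, and a $\tau$-generic $b$ ends in $\overline K$ if and only if it ends in $K$. To see this, for $x\in\overline K$ let $m(x)$ be least with $x\in\partial^{m(x)}K$. The set
$$L=\{x\cat\langle u\rangle\mid x\in\overline K\text{ and }x\cat\langle u\rangle\in\partial^{\max(m(x)-1,0)}K\}$$
belongs to $\tau$, and $\overline K\s\partial L$. If $b$ ends in $\overline K$, it ends in $L$. So $m(b\res n)$ eventually decreases to $0$ and stays there.

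We now show by induction that the set described by each node of $S$ is decided by a stable member of $\tau$. Suppose that a basic set depends on $b(n)$. By Claim~\ref{claim:trace}, there is $K\in\tau$ such that $K\cap\tau$ consists of those $x\in\tau$ of length greater than $n$ whose $n$-th entry satisfies the basic condition. By elementarity $K$ is closed under extensions, so $K\s\partial K$ and $\overline K$ is as required. For complements, note that by \eqref{eq:generic} a $\tau$-generic sequence ends either in a given stable $K\in\tau$ or in $\cT\setminus K$.

Consider a union $\bigcup_{i\in J}A_i$, where $J$ is a set of earlier nodes and $K_i\in\tau$ decides $A_i$. By the first observation, $\langle K_i\mid i\in J\rangle$ is $\tau$-definable. For $x\in\tau\cap\bigcup_iK_i$ let $i(x)$ be least with $x\in K_{i(x)}$. By Claim~\ref{claim:trace} there are $K,L\in\tau$ with
$$K\cap\tau=\tau\cap\bigcup_{i\in J}K_i,\qquad
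L\cap\tau=\{x\cat\langle u\rangle\in\tau\mid x\in K\text{ and }x\cat\langle u\rangle\in K_{i(x)}\}.$$
For $x\in K\cap\tau$, the sets $L$ and $K_{i(x)}$ contain the same immediate successors of $x$ in $H$, and hence the same immediate successors. As $K_{i(x)}$ is stable, $x\in\partial L$. Elementarity now gives $L\s K\s\partial L\s\partial K$.

We check that $\overline K$ decides the union. Let $b$ be $\tau$-generic. If $b\in A_i$, then $b$ ends in $K_i$, and so in $\overline K$. Conversely, if $b$ ends in $\overline K$, then it ends in $K$ and therefore in $L$. Thus $i(b\res(n+1))\leq i(b\res n)$ for all large $n$. These indices are eventually equal to some $i$, and then $b\in A_i$.
\end{proof}

By Fodor's lemma, a single stable $K$ decides $A$ over stationarily many $\tau$. By Lemma~\ref{lem:closure}, it does so over club many $\tau$.

\begin{claim}\label{claim:typical}
If a stable $K$ decides $A$ over club many $\tau$, then for almost every chain $g$ we have $g\res\ell_\alpha(g)\in X$ if and only if $\emptyset\in K$.
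\end{claim}
\begin{proof}[Proof of claim]
Let $p$ code $K$, $f$, $Y$, the club, and a parameter given by the tail principle for the properties ``$g\res\ell_\beta(g)\in X'$'', where $\beta<\alpha$ and $X'\in U_\beta$. Let $g$ be a $p$-chain with models $H_\delta$. Set $\delta_0=0$, let $\delta_{n+1}$ be the least $f(b\res n)$-point above $\delta_n$, and let $b(n)=g\res[\delta_n,\delta_{n+1})$.

Since $f$ is a schedule, $\sup_n\delta_n$ is an $\alpha$-point. No $\delta\in(\delta_n,\delta_{n+1}]$ is an $\alpha$-point, because $f(b\res n)\in g(\delta_n)$ and there is no $f(b\res n)$-point in $(\delta_n,\delta)$. Hence $g\res\ell_\alpha(g)$ is the concatenation of $b$.

We have $b\res n\in H_{\delta_n}$. By Lemma~\ref{lem:points}(2) and the choice of $p$, the block $b(n)$ lies in every member of $U_{f(b\res n)}\cap H_{\delta_n}$. So \eqref{eq:generic} holds at $n$ for every subset of $\cT$ in $H_{\delta_n}\cap M$. It follows that $b$ is $\tau$-generic for $\tau=Y\cap\bigcup_nH_{\delta_n}$, which belongs to the club. It also follows that $b\res n\in K$ if and only if $\emptyset\in K$, for every $n$. Thus $b\in A$ if and only if $\emptyset\in K$.
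\end{proof}

So $U_\alpha$ contains $X$ or its complement. Moreover, $X\in U_\alpha$ if and only if, for some schedule, a stable set containing $\emptyset$ decides $A$ over club many $\tau$. By Lemma~\ref{lem:closure}, this is a definition of the required kind.
\end{proof}

\subsection{Large trees}

For a sequence $t$ of sets and $\rho<\theta$, let $t\cap\rho$ be the sequence obtained by intersecting each entry with $\rho$. A set $E\s\cS$ has \emph{level $\rho$} if the truth of $t\in E$ depends only on $t\cap\rho$. It is \emph{bounded} if it has some level $\rho<\theta$. Write $E_t=\{u\mid t\cat u\in E\}$.

\begin{definition}
Let $\cF$ be the family of bounded sets $E\in\mathcal P(\cS)\cap M$ such that, for each $\alpha<\theta$, almost every chain $g$ satisfies $g\res\delta\in E$ for all $\delta\leq\ell_\alpha(g)$. A \emph{large tree} is a set $T\in\cF$, closed under initial segments, such that $T_t\in\cF$ for all $t\in T$.
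\end{definition}

By Theorem~\ref{thm:partition}, $\cF$ belongs to $M$ and is definable there from $\mu$ and $\theta$. It is a countably complete filter on the bounded sets of $M$, and all its members contain the empty sequence. Large trees are closed under countable intersections and under $T\mapsto T_t$ for $t\in T$.

\begin{lemma}\label{lem:hit}
For each $\rho<\theta$ there is $\alpha_\rho<\theta$ with the following property. If $K\in M$ has level $\rho$, $\cS\setminus K\notin\cF$ and $\alpha_\rho\leq\alpha<\theta$, then almost every chain $g$ has $g\res\delta\in K$ for some $\delta\leq\ell_\alpha(g)$.
\end{lemma}
\begin{proof}
Since each $U_\beta$ is an ultrafilter, for every such $K$ there is $\beta<\theta$ such that the sequences with an initial segment in $K$ form a set in $U_\beta$. There are fewer than $\theta$ sets of level $\rho$, and $\ell_\beta(g)\leq\ell_\alpha(g)$ for $\beta\leq\alpha$. So we may take the supremum of these $\beta$.
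\end{proof}

\begin{lemma}\label{lem:tree}
Every $E\in\cF$ contains a large tree.
\end{lemma}
\begin{proof}
Let $E$ have level $\rho$, and let $E^*$ be the set of those $t$ such that $E_{t\res\delta}\in\cF$ for all $\delta\leq\lh(t)$. Then $E^*\s E$ belongs to $M$, has level $\rho$ and is closed under initial segments. Also $(E^*)_t=(E_t)^*$ for $t\in E^*$. So it suffices to prove that $E^*\in\cF$ whenever $E\in\cF$.

Fix $\alpha\geq\alpha_\rho$. Almost every chain $g$ has $\alpha\in g(0)$ and $g\res\gamma\in E$ for all $\gamma\leq\ell_{\alpha+1}(g)$. Suppose that $\delta\leq\ell_\alpha(g)$ and $E_{g\res\delta}\notin\cF$. By the tail principle, we may assume that $g^\delta$ satisfies the conclusion of Lemma~\ref{lem:hit} for $\cS\setminus E_{g\res\delta}$. Then $g$ leaves $E$ no later than its first $\alpha$-point above $\delta$. That point is below $\ell_{\alpha+1}(g)$, a contradiction. Hence $g\res\ell_\alpha(g)\in E^*$.
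\end{proof}

\subsection{Reducing the support of a coloring}

For $e\in{}^\omega\theta$ and $\sigma\in\Pc(\theta)$ let
$$\chi_e(\sigma)=\langle\sup(\sigma\cap e(n))\mid n<\omega\rangle.$$
The \emph{$(\rho,e)$-trace} of a sequence $t$ is the pair $(t\cap\rho,\chi_e\circ t)$. We write $e\leq\eta$ if $e(n)\leq\eta$ for all $n$. If also $\rho\leq\eta$, then the trace is determined by $t\cap\eta$.

Let $\rho<\theta$ and $Z\in M\cap V_\theta$. A \emph{$(\rho,Z)$-coloring with support $e$} is a function $F\colon\cS\to\mathcal P(Z)$ in $M$ such that $F(t)$ depends only on the $(\rho,e)$-trace of $t$. Write $F\sim F'$ if $\{t\mid F(t)=F'(t)\}\in\cF$. This is an equivalence relation.

\begin{theorem}\label{thm:reduction}
For all $\rho<\theta$ and $Z\in M\cap V_\theta$ there is $\eta\in[\rho,\theta)$ such that every $(\rho,Z)$-coloring is equivalent to one with a support $e\leq\eta$.
\end{theorem}
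\begin{proof}
For a $(\rho,Z)$-coloring $F$, let $r(F)$ be the least $\eta$ such that $F$ is equivalent to a $(\rho,Z)$-coloring with a support $e\leq\eta$. Let $R\s\theta$ be the range of $r$. We must show that $R$ is bounded.

Choose a measurable $\kappa<\theta$ with $\rho,Z\in V_\kappa$, and let $j\colon V\to V'$ be as in Lemma~\ref{lem:j}. The function $r$ is definable in $M$ from $\mu$, $\theta$, $\rho$ and $Z$. So $j(R)=R$ and $r(j(F))=j(r(F))$.

\begin{claim}
$j(F)\sim j(j(F))$ for every $(\rho,Z)$-coloring $F$.
\end{claim}
\begin{proof}[Proof of claim]
Let $e$ be a support of $F$. Then $F_1=j(F)$ and $F_2=j(F_1)$ are $(\rho,Z)$-colorings with supports $e_1=j\circ e$ and $e_2=j\circ e_1$.

Recall that $j``\lambda$ is cofinal in $j(\lambda)$ unless $\cf(\lambda)=\kappa$. No ordinal $j(\lambda)$ has cofinality $\kappa$ in $V$. Indeed, if $\cf(\lambda)\neq\kappa$, then $\cf(j(\lambda))=\cf(\lambda)$. If $\cf(\lambda)=\kappa$, then $j(\lambda)$ has cofinality $j(\kappa)$ in $V'$, and $V'$ is closed under $\kappa$-sequences. Therefore $j``e_1(n)$ is cofinal in $e_2(n)$ for every $n$.

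Let $\sigma=H\cap\theta$, where $H\prec V_\Lambda$ is countable and contains $e_1$ and $j\res\theta$. By elementarity of $H$, and since $j(\sigma)=j``\sigma$,
$$\sup(\sigma\cap e_2(n))=\sup j``(\sigma\cap e_1(n))=\sup(j(\sigma)\cap e_2(n)).$$
Also $j(\sigma)\cap\rho=\sigma\cap\rho$. So if $t\in\cS$ is an initial segment of an $(e_1,j\res\theta)$-chain, then $t$ and $j(t)=j\circ t$ have the same $(\rho,e_2)$-trace. As $F_1(t)\in V_\kappa$, we obtain
$$F_2(t)=F_2(j(t))=j(F_1(t))=F_1(t).$$
The set on which $F_1$ and $F_2$ agree is bounded and belongs to $M$, so it lies in $\cF$.
\end{proof}

Let $\xi=r(F)$. By the claim, $j(\xi)=j(j(\xi))$, and hence $\xi=j(\xi)$. So $j$ fixes $R$ pointwise. If $R$ had a $\kappa$-th element, $j$ would move it to the $j(\kappa)$-th element of $R$. Thus $R$ has order type at most $\kappa$, and it is bounded in $\theta$.
\end{proof}

\section{The model}\label{sec:model}

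\subsection{The forcing and its constellation lemma}

\begin{definition}
The poset $\mathbb P\in M$ consists of the pairs $\langle s,T\rangle$ with $s\in\cS$ and $T$ a large tree. We set $\langle s',T'\rangle\leq\langle s,T\rangle$ if $s'=s\cat u$ for some $u\in T$ with $T'\s T_u$.
\end{definition}

Conditions with the same stem are compatible. Let $G\s\mathbb P$ be generic over $V$, and let $\bg$ be the union of the stems in $G$. By Lemma~\ref{lem:points}(4), large trees contain sequences of all countable lengths, so $\bg$ has length $\omega_1$. If $\langle s,T\rangle\in G$, then $\bg\res[\lh(s),\delta)\in T$ for all $\delta\in[\lh(s),\omega_1)$. For each $\xi<\theta$, the sequences all of whose entries contain $\xi$ form a set in $\cF$. By Lemma~\ref{lem:tree} and density,
\begin{equation}\label{eq:cover}
\text{each $\xi<\theta$ belongs to $\bg(\delta)$ for all large $\delta<\omega_1$.}
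\end{equation}

Let $\cG$ be the set of all sequences obtained from some $\chi_e\circ\bg$, $e\in{}^\omega\theta$, by replacing a proper initial segment with a sequence in $M$ of the same length and with values in ${}^\omega\theta$.

\begin{definition}
$N$ is the class of sets which are hereditarily ordinal definable in $M[G]$ from finitely many members of $\Omega\cup\cG\cup\{\mu,\cG\}$.
\end{definition}

As usual, $N$ is a model of $\zf$, and $M\cup\cG\s N$. Countably many sequences $e$ from $V$ can be merged into one. In particular, each member of $N$ is ordinal definable in $M[G]$ from $\mu$, $\cG$, one $x\in\Omega$ and one $\chi_e\circ\bg$.

A \emph{$(\rho,e)$-statement} is a sentence of the forcing language over $M$ whose only parameters are check names and the canonical names for $\cG$ and for the $(\rho,e)$-trace of $\bg$. A \emph{$\rho$-statement} is a $(\rho,e)$-statement with $e\leq\rho$. A sequence $t\in\cS$ \emph{settles} $\varphi$ if $\langle t,T\rangle\Vdash\varphi$ for some $T$.

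\begin{lemma}[Constellation]\label{lem:const}
Let $\varphi$ be a $(\rho,e)$-statement.
\begin{enumerate}
\item Whether $t$ settles $\varphi$ depends only on the $(\rho,e)$-trace of $t$.
\item No $t$ settles both $\varphi$ and $\neg\varphi$.
\item $M[G]\models\varphi$ if and only if $\bg\res\delta$ settles $\varphi$ for all large $\delta<\omega_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $t$ and $t'$ have the same trace, and hence the same length. The map $\langle t\cat u,T'\rangle\mapsto\langle t'\cat u,T'\rangle$ is an isomorphism between the cones below $\langle t,T\rangle$ and $\langle t',T\rangle$. Corresponding generic filters give the same extension of $M$, the same set $\cG$ and the same $(\rho,e)$-trace.

(2) holds because conditions with the same stem are compatible.

(3) Suppose that $\langle s,T\rangle\in G$ forces $\varphi$. If $\bg\res\delta=s\cat u$, then $\langle\bg\res\delta,T_u\rangle\leq\langle s,T\rangle$, so $\bg\res\delta$ settles $\varphi$. For the converse, apply this to $\neg\varphi$ and use (2).
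\end{proof}

\subsection{Capturing}

For a sequence of sets $\langle a_\delta\mid\gamma\leq\delta<\omega_1\rangle$, let $\liminf_\delta a_\delta$ be the set of points lying in $a_\delta$ for all large $\delta$.

\begin{lemma}[Capturing]\label{lem:capture}
For each $\beta<\theta$ there are $\rho_\beta<\theta$, $Z_\beta\in M\cap V_\theta$ and a function $h_\beta$ on $Z_\beta$ such that $V_\beta^N\s\ran(h_\beta)$ and $h_\beta$ is definable in $M[G]$ from $\bg\cap\rho_\beta$ and parameters in $M$.
\end{lemma}
\begin{proof}
We define $\rho_\beta$ and $Z_\beta$ by recursion in $M$, and $h_\beta$ by recursion in $M[G]$. Start with $\rho_0=\omega$ and $Z_0=\emptyset$. At limit stages take suprema and disjoint unions; these stay below $\theta$ because $\theta$ is inaccessible in $V$.

Let $\rho_{\beta+1}$ be the least $\eta$ given by Theorem~\ref{thm:reduction} for $\rho_\beta$ and $Z_\beta$. Let $Z_{\beta+1}$ be the set of pairs $(\gamma,f)$, where $\gamma<\omega_1$ and $f\in M$ maps $\{t\cap\rho_{\beta+1}\mid t\in\cS\}$ into $\mathcal P(Z_\beta)$. Set
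$$h_{\beta+1}(\gamma,f)=h_\beta``\Bigl(\liminf_\delta f\bigl((\bg\cap\rho_{\beta+1})\res[\gamma,\delta)\bigr)\Bigr).$$
The definability requirement is clear, and it remains to check the successor step of the inclusion.

Let $B\in N$ be a subset of $V_\beta^N$. For some $e$, there are $(\rho_\beta,e)$-statements $\varphi_z$, uniform in $z\in Z_\beta$, which express ``$h_\beta(z)\in B$''. Let $F(t)$ be the set of those $z$ such that $t$ settles $\varphi_z$. By Lemma~\ref{lem:const}, $F$ is a $(\rho_\beta,Z_\beta)$-coloring and
$$h_\beta^{-1}(B)=\liminf_\delta F(\bg\res\delta).$$
Consider any condition $\langle s,T\rangle$. The map $u\mapsto F(s\cat u)$ is also a $(\rho_\beta,Z_\beta)$-coloring. By Theorem~\ref{thm:reduction} and Lemma~\ref{lem:tree}, there are a large tree $T'\s T$ and a function $f\in M$ such that $F(s\cat u)=f(u\cap\rho_{\beta+1})$ for all $u\in T'$. By density, some such $\langle s,T'\rangle$ belongs to $G$. Then $B=h_{\beta+1}(\lh(s),f)$.
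\end{proof}

\begin{prop}\label{prop:zf}
If $\beta<\theta$, then every function $k\colon V_\beta^N\to\theta$ in $N$ has bounded range. Consequently, $V_\theta^N\models\zf$.
\end{prop}
\begin{proof}
For some $\rho\in[\rho_\beta,\theta)$, the assertions ``$k(h_\beta(z))=\xi$'' are expressed by $\rho$-statements, uniformly in $z\in Z_\beta$ and $\xi<\theta$. We phrase these so that, for fixed $z$, they are pairwise contradictory. Let $D\in M$ be the set of those $\xi$ for which some $t$ settles one of the statements with value $\xi$. By Lemma~\ref{lem:const}(3), $\ran(k)\s D$. By Lemma~\ref{lem:const}(1) and (2), each pair $(z,t\cap\rho)$ contributes at most one element to $D$. So $|D|<\theta$ in $V$, and $D$ is bounded.

This gives Replacement in $V_\theta^N$. The other axioms hold in every limit rank of $N$ above $\omega$.
\end{proof}

\subsection{Dependent Choice}

The union of a countable increasing sequence of nodes of a large tree need not belong to the tree. We obtain lower bounds by working along a single chain.

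\begin{prop}\label{prop:dc}
$V_\theta^N\models\dc$.
\end{prop}
\begin{proof}
Let $X\in V_\theta^N$ be non-empty, and let $R\in N$ be a relation on $X$ in which every element has a successor.

We first index $X$ by parameters from $M$. Send $y\in X$ to the least $\eta$ such that $y$ is ordinal definable in $M[G]$ from $\mu$, $\cG$, a member of $\Omega$ and a member of $\cG$ with values in ${}^\omega\eta$. This map belongs to $N$, so it is bounded in $\theta$ by Proposition~\ref{prop:zf}. By \eqref{eq:cover}, if a tail of $\chi_e\circ\bg$ takes values in ${}^\omega\eta$, then $e\leq\eta$. So there is $\rho<\theta$ such that $X$, $R$ and all members of $X$ are each ordinal definable from $\mu$, $\cG$, some $x\in\Omega$ and some $\chi_e\circ\bg$ with $e\leq\rho$.

An \emph{index} is a triple $w=(\xi,x,e)$ with $\xi<\theta$, $x\in\Omega$ and $e\leq\rho$. Let $[w]$ be the $\xi$-th member of $X$, if there is one, in the canonical well-ordering of the sets that are ordinal definable in $M[G]$ from $\mu$, $\cG$, $x$ and $\chi_e\circ\bg$. Since $N$ has no map from $X$ onto $\theta$, every member of $X$ has an index. Any sequence $\langle w_n\mid n<\omega\rangle\in V$ of indices belongs to $M$. Merging its third coordinates, we see that if all the $[w_n]$ are defined, then $\langle[w_n]\mid n<\omega\rangle\in N$. Fixing definitions of $X$ and $R$, we may regard ``$[w]\in X$'' and ``$[w]\mathrel R[w']$'' as $\rho$-statements.

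Let $\langle s,T\rangle$ be any condition which forces that every member of $X$ has an $R$-successor in $X$ with an index, and which forces $[w_\emptyset]\in X$ for some index $w_\emptyset$. By density, it suffices to find a sequence of indices and an extension of $\langle s,T\rangle$ forcing that each of their values is $R$-related to the next.

Working in $V$, we recursively declare certain $\vec u\in{}^{<\omega}\cS$ to be \emph{active}. To each active $\vec u$, with concatenation $\bar u$, we attach an index $w_{\vec u}$ and a condition
$$q_{\vec u}=\langle s\cat\bar u,T^{\vec u}\rangle\leq\langle s,T\rangle$$
which forces $[w_{\vec u}]\in X$. The empty sequence is active, with $T^\emptyset=T$. For active $\vec u$ let
$$K^{\vec u}=\{v\in\cS\mid s\cat\bar u\cat v\text{ settles ``$[w_{\vec u}]\mathrel R[w]$'' for some index }w\}.$$
For each $v\in K^{\vec u}\cap T^{\vec u}$, declare $\vec v=\vec u\cat\langle v\rangle$ active. Choose $w_{\vec v}$ and $T^{\vec v}\s(T^{\vec u})_v$ such that $q_{\vec v}\Vdash[w_{\vec u}]\mathrel R[w_{\vec v}]$.

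The set $K^{\vec u}$ belongs to $M$, and it has level $\rho$ by Lemma~\ref{lem:const}. Moreover, $\cS\setminus K^{\vec u}\notin\cF$. Otherwise there would be a large tree $T'\s T^{\vec u}$ disjoint from $K^{\vec u}$, and no extension of $\langle s\cat\bar u,T'\rangle$ could specify an index for a successor of $[w_{\vec u}]$.

Let $\alpha=\alpha_\rho$ be as in Lemma~\ref{lem:hit}. If $\bar u=g\res\delta$ for a chain $g$ with models $H_\gamma$, then $\vec u\in H_\delta$. So the tail principle gives a chain $g$ with $\alpha\in g(0)$ such that, whenever $\vec u$ is active and $\bar u=g\res\delta$,
\begin{enumerate}
\item[(a)] $g^\delta\res\varepsilon\in K^{\vec u}$ for some $\varepsilon\leq\ell_\alpha(g^\delta)$, and
\item[(b)] $g^\delta\res\varepsilon\in T^{\vec u}$ for all $\varepsilon\leq\ell_{\alpha+1}(g^\delta)$.
\end{enumerate}
Let $\delta^*=\ell_{\alpha+1}(g)$. Starting with $\vec u_0=\emptyset$ and repeatedly appending the block given by (a), we obtain active sequences $\vec u_0\subset\vec u_1\subset\cdots$ with concatenations $g\res\delta_n$. Since $\delta^*$ is a limit of $\alpha$-points, $\delta_n<\delta^*$ for all $n$. Hence $\delta^*$ is the least $(\alpha+1)$-point above each $\delta_n$. By (b), the segment $v_n=g\res[\delta_n,\delta^*)$ belongs to $T^{\vec u_n}$. Therefore
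$$\Bigl\langle s\cat(g\res\delta^*),\ \bigcap_{n<\omega}(T^{\vec u_n})_{v_n}\Bigr\rangle$$
is a condition in $\mathbb P$, by Lemma~\ref{lem:closure}, and it extends every $q_{\vec u_n}$. It forces $[w_{\vec u_n}]\mathrel R[w_{\vec u_{n+1}}]$ for all $n$.
\end{proof}

\subsection{Cofinalities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an inaccessible $\Lambda>\theta$. Then (W) holds by Fact~\ref{fact:woodin}, so we may form $N$. Clause (1) follows from Propositions~\ref{prop:zf} and~\ref{prop:dc}.

Let $\lambda<\theta$ be a limit ordinal. If $\cf^V(\lambda)=\omega$, then a cofinal $\omega$-sequence belongs to $M$. Otherwise $\delta\mapsto\sup(\bg(\delta)\cap\lambda)$ maps $\omega_1^V$ into $\lambda$. This map belongs to $N$, and it is cofinal by \eqref{eq:cover}. So every limit ordinal has cofinality at most $\omega_1^V$ in $V_\theta^N$.

By $\dc$, every successor aleph of $V_\theta^N$ has uncountable cofinality there. In particular, the $\omega_1$ of that model is regular, and so it equals $\omega_1^V$. Clauses (2) and (3) follow.
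\end{proof}

\section{Open Questions}\label{sec:open}

The proof uses only (W) and the cardinals $\theta<\Lambda$, and we have no reason to think that our hypothesis is optimal.

\begin{question}
What is the consistency strength of $\zf+\dc+{}$``$\omega_1$ is the only uncountable regular cardinal''?
\end{question}

Our method depends on the club filter on \emph{countable} sets being an ultrafilter, so it does not directly apply to stronger forms of choice.

\begin{question}
Is $\zf+\dc_{\omega_1}$ consistent with $\omega_1$ and $\omega_2$ being the only uncountable regular cardinals?
\end{question}

Finally, Theorem~\ref{thm:reduction} bounds the number of new subsets of $\omega_1$ in $N$, but does not say what they are.

\begin{question}
Can $\omega_1$ be measurable in a model of $\zf+\dc$ in which it is the only uncountable regular cardinal?
\end{question}

\end{document}
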